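\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,bbm}
\usepackage[a4paper]{geometry}

\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\BMOA}{BMOA}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbbm{1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{\bf Remark}

\begin{document}

\title[Hankel operators and the cubic Szeg\H{o} equation in $L^p$]{Hankel operators with $L^p$ symbols and sharp well-posedness of the cubic Szeg\H{o} equation}
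\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the flow of the cubic Szeg\H{o} equation on the unit circle extends continuously to the Hardy class $H^p$ for every $1<p<\infty$, with bounds uniform in time. For $0<p\leq1$ this fails in $H^p$, but holds in the quotient of $L^p$ by the anti-analytic functions. We also prove that distributional solutions are unique in the class $L^3$ in space and time. The main tool is an $L^p$ version of Nehari's theorem for unbounded Hankel operators.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec.a}

\subsection{Hankel operators with $L^p$ symbols}
For $0<p\leq\infty$, we regard the Hardy class $H^p$ as a closed subspace of $L^p=L^p(\bbT)$ and set $H^p_-=\{\ov{zg}: g\in H^p\}$. The Szeg\H{o} projection is denoted by $\bbP$. For $u\in H^\infty$, the anti-linear Hankel operator $H_u$ acts on $H^2$ by $H_uf=\bbP(u\ov f)$. G\'erard and Pushnitski \cite{GP} developed the theory of the unbounded operators $H_u$ with $u\in H^2$. We shall need symbols that are not square integrable.

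Let us write $\varphi\sim\psi$ if $\varphi-\psi\in H^r_-$ for some $r>0$. This relation is preserved under multiplication by $\ov f$, $f\in H^2$. By Smirnov's theorem (see \cite[Chapter 2]{Duren}),
\begin{equation}
H^r_-\cap L^p\subset H^p_-,\qquad r,p>0.
\label{a1}
\end{equation}
For $0<p<\infty$, let $X^p=L^p/H^p_-$ be the space of equivalence classes of $L^p$ functions, with
$$
\norm{u}_{X^p}=\inf\{\norm{\varphi}_{L^p}: \varphi\text{ belongs to the class }u\}.
$$
Any function $\varphi$ in the class $u$ is called a \emph{symbol} of $u$. Each $X^p$ is a complete metric space in which the polynomials in $z$ are dense. By \eqref{a1}, $X^q\subset X^p$ for $q>p$; we denote the union of all these spaces by $X$. The projection $\bbP$ identifies
\begin{itemize}
\item $X^p$ with $H^p$ for $1<p<\infty$, with equivalent norms (M.~Riesz's theorem);
\item $X^1$ with the space $\bbP L^1$ of Cauchy transforms of integrable functions.
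\end{itemize}

For $u\in X$ with a symbol $\varphi$, we define $H_u$ on the maximal domain:
\begin{equation}
\Dom H_u=\{f\in H^2: \varphi\ov f\sim h\text{ for some }h\in H^2\},\qquad H_uf=h.
\label{a2}
\end{equation}
Here $h$ is unique by \eqref{a1}, and the choice of $\varphi$ is immaterial. For $u\in H^2$ this is the operator of \cite{GP}. For $u\notin H^2$, the constant function $\1$ is not in its domain.

\begin{theorem}\label{thm.a1}
Let $0<p<\infty$, let $\varphi\in L^p$ be a symbol of $u$, and let $w\in L^p$, $w\geq\abs{\varphi}$. Then:
\begin{enumerate}[\rm (i)]
\item
the set $D_w=\{f\in H^2: wf\in L^2\}$, on which $H_uf=\bbP(\varphi\ov f)$, is dense in $H^2$, and is dense in $\Dom H_u$ in the graph norm;
\item
$\jap{H_uf,g}=\jap{H_ug,f}$ for all $f,g\in\Dom H_u$;
\item
if $f,h\in H^2$ satisfy $\jap{H_ug,f}=\jap{h,g}$ for all $g\in\Dom H_u$, then $f\in\Dom H_u$ and $H_uf=h$.
\end{enumerate}
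\end{theorem}

Parts (ii) and (iii) say that $H_u$ coincides with its anti-linear adjoint. Hence $H_u$ is closed and, by von Neumann's theorem, the linear operator $H_u^2$ is self-adjoint and non-negative. Let $\abs{H_u}$ be its square root, and let $\rho_u$ be the spectral measure of $\abs{H_u}$ associated with $\1$. This is a probability measure on $[0,\infty)$. Our first main result is that it determines the size of $u$ in every $X^p$.

\begin{theorem}\label{thm.a2}
Let $0<p<\infty$ and $u\in X$. Then $u\in X^p$ if and only if $\1\in\Dom\abs{H_u}^{p/2}$, and in this case
$$
C_p^{-1}\norm{u}_{X^p}^p\leq\int_0^\infty s^p\,d\rho_u(s)\leq C_p\norm{u}_{X^p}^p .
$$
\end{theorem}

\subsection{Discussion}
Nehari's theorem (see \cite{Peller}) identifies $\norm{H_u}$ with the smallest $L^\infty$ norm of a symbol. Theorem~\ref{thm.a2} is its counterpart for finite $p$. The cases $p=2$ and $p=4$ follow from the known identities $\norm{H_u\1}=\norm{u}$ and $2\norm{H_u^2\1}^2=\norm{u}_{H^4}^4+\norm{u}^4$, see \cite{GG00,GP}. In contrast with Peller's description of the Schatten classes \cite{Peller}, which leads to Besov spaces, Theorem~\ref{thm.a2} involves no smoothness.

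Its proof rests on the observation that $(I+xH_u^2)^{-1}\1$ and its image under $H_u$ are bounded functions, uniformly in $u$. This comes from the pointwise identity \eqref{b3}, an analogue of an identity in the Adamyan--Arov--Krein solution of the Nehari problem \cite{AAK}.

For $u\in H^2$, Theorem~\ref{thm.a1} is due to G\'erard and Pushnitski \cite{GP}, with polynomials in place of $D_w$; their proof uses the invariant subspaces of $S\oplus S^*$. Positive semi-definite Hankel matrices, including those with rows outside $\ell^2$, were treated by Berg and Szwarc \cite{BS}, and integral Hankel operators by Pushnitski and Treil \cite{PT}. We use cut-offs by outer functions, a standard device in the interpolation of Hardy spaces (see e.g. \cite{Kis}).

\subsection{The flow of the cubic Szeg\H{o} equation}
G\'erard and Grellier \cite{GG00} introduced the equation
\begin{equation}
i\partial_tu=\bbP(\abs{u}^2u),
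\label{a3}
\end{equation}
found its Lax pair, and proved global well-posedness in $H^2\cap W^{s,2}(\bbT)$ for $s\geq1/2$. We call the elements of $H^2\cap C^\infty(\bbT)$ \emph{smooth}, and denote by $\Phi(t)$ the flow on smooth data. G\'erard and Koch \cite{GK} proved well-posedness in $\BMOA$ and ill-posedness in $H^\infty$.

The closest earlier result is \cite[Theorem 1.2]{GP}: the flow extends continuously to $H^2$, and the extension preserves the $H^2$ and $H^4$ norms. This has since been carried over to the real line \cite{GP2} and to the matrix equation \cite{GLM}, in both cases for square integrable data. Our second main result covers the whole Lebesgue scale, on both sides of $p=2$.

\begin{theorem}\label{thm.a3}
For every $0<p<\infty$, the map $(t,u)\mapsto\Phi(t)u$ has a unique continuous extension $\bbR\times X^p\to X^p$. The extensions agree for different $p$, and for all $u\in X^p$ and $t,t'\in\bbR$:
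\begin{enumerate}[\rm (i)]
\item $\Phi(t+t')u=\Phi(t)\Phi(t')u$;
\item $\rho_{\Phi(t)u}=\rho_u$;
\item $C_p^{-1}\norm{u}_{X^p}\leq\norm{\Phi(t)u}_{X^p}\leq C_p\norm{u}_{X^p}$.
\end{enumerate}
In particular, for $1<p<\infty$ the flow is continuous on $H^p$ and
$$
\sup_{t\in\bbR}\norm{\Phi(t)u}_{H^p}\leq C_p\norm{u}_{H^p}.
$$
\end{theorem}

For $p<3$ the trajectories are solutions only as limits of smooth ones, as in \cite{GP}. For $p<1$ the Fourier coefficients are not even continuous on $X^p$. On the other hand, whenever the nonlinearity is integrable, the equation itself singles out the flow. By a \emph{weak solution} on a compact interval $I$ we mean a function $u\in L^3(I;H^3)$ that satisfies \eqref{a3} in the sense of distributions.

\begin{theorem}\label{thm.a4}
For every $u_0\in H^3$, the function $\Phi(t)u_0$ is a weak solution. Conversely, every weak solution $u$, after a modification on a null set of times, belongs to $C(I;H^3)$ and satisfies $u(t)=\Phi(t-t_0)u(t_0)$ for all $t,t_0\in I$.
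\end{theorem}

Thus \eqref{a3} is unconditionally globally well-posed in $H^p$ for $3\leq p<\infty$. To our knowledge, uniqueness was previously known only for solutions with values in $\BMOA$ \cite{GK}.

Theorem~\ref{thm.a3} is sharp in the Hardy scale, and it has no analogue in the Sobolev scale.

\begin{proposition}\label{prp.a5}
Let $Y=H^p$ with $0<p\leq1$, or $Y=W^{s,2}(\bbT)$ with $0<s<1/2$. There exist smooth $u_n$ and positive $t_n\to0$ such that $\norm{u_n}_Y\to0$ and $\norm{\Phi(t_n)u_n}_Y\to\infty$.
\end{proposition}

So for $0<p<\infty$, the flow has a jointly continuous extension to $H^p$ if and only if $p>1$. Combining the proposition with \cite{GG00} and with the norm inflation for $s<0$ from \cite{GP}, we see that it has such an extension in the $W^{s,2}$ topology if and only if $s=0$ or $s\geq1/2$. For $0<s<1/2$, the failure of \emph{uniform} continuity was already known \cite{GG00}.

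The proof of Theorem~\ref{thm.a3} follows the scheme of \cite{GP}: a version of the explicit formula of \cite{GG2} gives weak convergence, and a Parseval identity for an auxiliary isometry $\Sigma$ upgrades it to strong convergence. Two ingredients of \cite{GP} are lost when $u\notin H^2$: the conserved $H^2$ norm, and the trace class bound for $\Sigma$, which is proportional to $\norm{u}^2$. We replace the first by Theorem~\ref{thm.a2} and the second by a trace class bound localised in the spectrum of $H_u^2$.

\subsection{The structure of the paper}
Theorems~\ref{thm.a1} and \ref{thm.a2} are proved in Sections~\ref{sec.b} and \ref{sec.c}. In Section~\ref{sec.d} we deduce Theorem~\ref{thm.a3} from the Parseval identity and prove Proposition~\ref{prp.a5}. The Parseval identity is proved in Section~\ref{sec.e}, and Theorem~\ref{thm.a4} in Section~\ref{sec.f}.

\subsection{Notation}
Integrals over $\bbT$ are taken with respect to the normalised Lebesgue measure. We write $\jap{f,g}=\int_\bbT f\ov g$, $\norm{f}=\norm{f}_{L^2}$ and $\wh f_n=\jap{f,z^n}$. The shift on $H^2$ is $Sf=zf$, the rank one operator $\jap{\cdot,f}f$ is denoted by $\Pi_f$, and $\norm{\cdot}_{\rm tr}$ is the trace norm. Functions are identified with their classes in $X$ where this causes no confusion. The constants $C_p$ depend only on $p$; we do not try to optimise them.

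\section{Unbounded Hankel operators}\label{sec.b}

\subsection{Proof of Theorem~\ref{thm.a1}}
For $\lambda>0$, let $\omega_\lambda$ be the outer function with $\abs{\omega_\lambda}=\min(1,\lambda/w)$ and $\omega_\lambda(0)>0$. Then $\omega_\lambda H^2\subset D_w$ and
\begin{equation}
\norm{\1-\omega_\lambda}^2\leq2(1-\omega_\lambda(0))\leq-2\log\omega_\lambda(0)=2\int_\bbT\log^+(w/\lambda).
\label{b1}
\end{equation}
Thus $\omega_\lambda\to1$ boundedly and in measure as $\lambda\to\infty$, and $D_w$ is dense in $H^2$. It is immediate from \eqref{a2} that for $b\in H^\infty$ and $f\in\Dom H_u$,
\begin{equation}
bf\in\Dom H_u,\qquad H_u(bf)=\bbP(\ov bH_uf).
\label{b2}
\end{equation}
In particular, $H_uSf=S^*H_uf$. Taking $b=\omega_\lambda$, we see that $\omega_\lambda f\to f$ in the graph norm, which proves (i).

For $f,g\in D_w$, both sides of (ii) equal $\int_\bbT\varphi\ov{fg}$. The general case follows from (i).

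To prove (iii), take $g=\omega_\lambda k$ with an arbitrary $k\in H^2$. The hypothesis then says that the $L^2$ function $\ov{\omega_\lambda}(\varphi\ov f-h)$ is orthogonal to $H^2$, so it lies in $H^2_-$. As $\lambda\to\infty$, it converges to $\varphi\ov f-h$ in $L^r$, where $1/r=1/p+1/2$. Since $H^r_-$ is closed, $\varphi\ov f\sim h$. \qed

\subsection{The strong resolvent convergence}
For $u\in X$ and $x>0$, we set
$$
R_x(u)=(I+xH_u^2)^{-1}.
$$
The next lemma extends \cite[Theorem 2.2]{GP}.

\begin{lemma}\label{lma.b1}
If $u_n\to u$ in $X^p$, then $R_x(u_n)\to R_x(u)$ and $H_{u_n}R_x(u_n)\to H_uR_x(u)$ strongly.
\end{lemma}
\begin{proof}
By scaling we may take $x=1$. Choose symbols $\varphi_n\to\varphi$ in $L^p$. It suffices to prove the claim along a subsequence of any given subsequence, so we may assume that $\varphi_n\to\varphi$ a.e. and that $w=\sup_n\abs{\varphi_n}\in L^p$. Then $H_{u_n}f\to H_uf$ for all $f\in D_w$.

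Consider the real-linear map $M_n(f,g)=(f+H_{u_n}g,\,g-H_{u_n}f)$ in $H^2\oplus H^2$, and the analogous map $M$ for $u$. By Theorem~\ref{thm.a1}(ii), the cross terms in $\norm{M_n(f,g)}^2$ cancel, so $\norm{M_n(f,g)}\geq\norm{(f,g)}$. Fix $k\in H^2$ and put $\xi_n=(R_1(u_n)k,H_{u_n}R_1(u_n)k)$; define $\xi$ likewise. Then $M_n\xi_n=M\xi=(k,0)$. For any $\zeta\in D_w\oplus D_w$,
$$
\norm{\xi_n-\zeta}\leq\norm{(k,0)-M_n\zeta}\to\norm{M(\xi-\zeta)}.
$$
By Theorem~\ref{thm.a1}(i), both $\norm{\xi-\zeta}$ and $\norm{M(\xi-\zeta)}$ can be made arbitrarily small. Hence $\xi_n\to\xi$.
\end{proof}

By the standard properties of strong resolvent convergence \cite[Section VIII.7]{RS1}, it follows that $\rho_{u_n}\to\rho_u$ weakly, and that $e^{it_nH_{u_n}^2}\to e^{itH_u^2}$ strongly if $t_n\to t$. All this also applies to the operator $\wt H_u:=H_{\ov zu}$, because multiplication by $\ov z$ is well defined and continuous on $X^p$. We write $\wt R_x(u)=(I+x\wt H_u^2)^{-1}$.

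\subsection{The functions $f_x$ and $h_x$}
Let
$$
f_x(u)=R_x(u)\1,\qquad h_x(u)=H_uf_x(u),\qquad J_x(u)=\jap{f_x(u),\1}\in(0,1].
$$
We omit the argument $u$ when it is fixed.

\begin{lemma}\label{lma.b2}
For all $u\in X$ and $x>0$,
\begin{gather}
\abs{f_x}^2+x\abs{h_x}^2=J_x\quad\text{a.e. on }\bbT,
\label{b3}\\
\wt R_x=R_x+xJ_x^{-1}\Pi_{h_x},\qquad S\wt R_xS^*=R_x-J_x^{-1}\Pi_{f_x}.
\label{b4}
\end{gather}
\end{lemma}
\begin{proof}
By Lemma~\ref{lma.b1}, we may assume that $u$ is smooth. For $n\geq0$, both $\jap{S^nh_x,H_uf_x}$ and $\jap{S^nf_x,H_uh_x}$ equal $\int_\bbT\ov uz^nf_xh_x$. Therefore
$$
\int_\bbT z^n(\abs{f_x}^2+x\abs{h_x}^2)=\jap{S^nf_x,(I+xH_u^2)f_x}=\jap{S^nf_x,\1}.
$$
This is $J_x$ for $n=0$ and zero for $n\geq1$, which gives \eqref{b3}.

Since $\wt H_u=S^*H_u=H_uS$, we have
\begin{equation}
\wt H_u^2=H_u^2-\Pi_u=S^*H_u^2S.
\label{b5}
\end{equation}
The first identity in \eqref{b4} is the inversion formula for a rank one perturbation, because $R_xu=h_x$ and $1-x\jap{R_xu,u}=J_x$. For the second, let $g\in H^2$. The vector $R_xg-J_x^{-1}\jap{g,f_x}f_x$ is orthogonal to $\1$, so it equals $Sk$ for some $k\in H^2$. Applying $S^*(I+xH_u^2)$ to it, we get $(I+x\wt H_u^2)k=S^*g$, as required.
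\end{proof}

\section{Proof of Theorem~\ref{thm.a2}}\label{sec.c}

\subsection{Bounded spectral cut-offs}
In this section the constants in $\lesssim$ depend only on $p$. Fix an integer $N$ with $N\min(1,p)\geq2$ and $4N>p+1$. For $\lambda>0$, set
$$
g_\lambda=\prod_{j=1}^N\bigl(I-R_{j/\lambda^2}\bigr)\1,\qquad k_\lambda=R_{(N+1)/\lambda^2}\,g_\lambda.
$$
By partial fractions, $\1-g_\lambda$ and $k_\lambda$ are linear combinations of the functions $f_{j/\lambda^2}$, $1\leq j\leq N+1$, with coefficients depending only on $N$. So \eqref{b3} gives the pointwise bounds
\begin{equation}
\abs{g_\lambda}+\abs{k_\lambda}\lesssim1,\qquad\abs{H_u(\1-g_\lambda)}\lesssim\lambda.
\label{c1}
\end{equation}
Put $\eps(\lambda)=\int\min(1,s/\lambda)^{4N}d\rho_u(s)$. By the spectral theorem,
\begin{equation}
\begin{gathered}
\norm{g_\lambda}^2+\norm{k_\lambda}^2+\lambda^{-2}\norm{H_uk_\lambda}^2+\lambda^{-4}\norm{H_u^2k_\lambda}^2\lesssim\eps(\lambda),\\
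\rho_u([\lambda,2\lambda])\lesssim\lambda^{-2}\norm{H_uk_\lambda}^2.
\end{gathered}
\label{c2}
\end{equation}

Later we shall need to control the tails of $\rho_u$, so we work with the weights
$$
\Psi_\Lambda(s)=s^p\min(1,s/\Lambda),\qquad\Lambda>0.
$$
They increase to $s^p$ as $\Lambda\to0$ and satisfy
\begin{equation}
y^{p+1}\Psi_\Lambda(s)\leq\Psi_\Lambda(ys)\leq y^p\Psi_\Lambda(s),\qquad0<y\leq1.
\label{c3}
\end{equation}

\subsection{The upper bound}
\begin{lemma}\label{lma.c1}
If $\varphi\in L^p$ is a symbol of $u$, then $\int\Psi_\Lambda\,d\rho_u\lesssim\int_\bbT\Psi_\Lambda(\abs{\varphi})$ for all $\Lambda>0$.
\end{lemma}
\begin{proof}
The right hand side is continuous in $\varphi\in L^p$, and the left hand side is lower semicontinuous by Lemma~\ref{lma.b1}. So we may assume that $\varphi$ is a trigonometric polynomial. Then $H_u$ is bounded and the left hand side is finite.

Let $0<\eta<1$, and let $\omega=\omega_{\eta\lambda}$ be the outer function from \eqref{b1} with $w=\abs{\varphi}$. Put $\ell(\lambda)=\int_\bbT\log^+(\abs{\varphi}/(\eta\lambda))$. Splitting $k_\lambda=\omega k_\lambda+(1-\omega)k_\lambda$ and using the symmetry of $H_u$, we get
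\begin{align*}
\norm{H_uk_\lambda}^2
&=\jap{\varphi\,\ov{\omega k_\lambda},H_uk_\lambda}+\jap{H_u^2k_\lambda,(1-\omega)k_\lambda}\\
&\leq\eta\lambda\norm{k_\lambda}\norm{H_uk_\lambda}+\norm{H_u^2k_\lambda}\norm{\1-\omega}\norm{k_\lambda}_{L^\infty}.
\end{align*}
By \eqref{b1}, \eqref{c1} and \eqref{c2}, this yields
$$
\rho_u([\lambda,2\lambda])\lesssim\eta\eps(\lambda)+\sqrt{\eps(\lambda)\ell(\lambda)}\lesssim\eta\eps(\lambda)+\eta^{-1}\ell(\lambda).
$$
We integrate this against $\Psi_\Lambda(\lambda)\,d\lambda/\lambda$. By \eqref{c3} and the condition $4N>p+1$, each of the integrals
$$
\int_{s/2}^s\Psi_\Lambda(\lambda)\frac{d\lambda}\lambda,\qquad
\int_0^\infty\min\Bigl(1,\frac s\lambda\Bigr)^{4N}\Psi_\Lambda(\lambda)\frac{d\lambda}\lambda,\qquad
\int_0^s\log\frac s\lambda\ \Psi_\Lambda(\lambda)\frac{d\lambda}\lambda
$$
is comparable to $\Psi_\Lambda(s)$. Hence, by Fubini's theorem,
$$
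\int\Psi_\Lambda\,d\rho_u\lesssim\eta\int\Psi_\Lambda\,d\rho_u+\eta^{-p-2}\int_\bbT\Psi_\Lambda(\abs{\varphi}).
$$
It remains to take $\eta$ small, depending only on $p$.
\end{proof}

\subsection{The lower bound}
For $j\in\bbZ$, we write $G_j=g_{2^j}$ and define
\begin{equation}
\psi_j(u)=H_u(\1-G_j)\cdot\ov{(1+G_j+\dots+G_j^{N-1})}.
\label{c4}
\end{equation}
By \eqref{c1}, $\abs{\psi_j}\lesssim2^j$. This function serves as a truncation of $u$ at height $2^j$.

\begin{lemma}\label{lma.c2}
Let $u\in X$ and $\int s^pd\rho_u<\infty$. Then $u\in X^p$ and, for all $K\in\bbZ$,
$$
\norm{u-\psi_K(u)}_{X^p}^p\lesssim\int\Psi_{2^K}\,d\rho_u.
$$
\end{lemma}
\begin{proof}
Let $\varphi\in L^r$ be a symbol of $u$, with $0<r\leq p$. Put $a_j=1-G_j^N$. By \eqref{a2}, $\varphi\ov{a_j}\sim\psi_j$. Since $a_{j+1}-a_j=a_{j+1}G_j^N-a_jG_{j+1}^N$, for $L>K$ we have
\begin{equation}
\varphi\ov{a_L}\sim\psi_K+\sum_{j=K}^{L-1}\chi_j,\qquad\chi_j=\psi_{j+1}\ov{G_j^N}-\psi_j\ov{G_{j+1}^N}.
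\label{c5}
\end{equation}
Clearly, $\sum_{j\geq K}\abs{\chi_j}\lesssim\sum_{j\geq K}2^j\abs{G_j}^N$. For any numbers $0\leq t_j\leq1$,
$$
\Bigl(\sum_{j\geq K}2^jt_j\Bigr)^p\lesssim\sum_{j\geq K}2^{jp}t_j^{\min(1,p)}.
$$
For $p\leq1$ this is subadditivity. For $p>1$, the partial sums $\sigma_j$ satisfy $\sigma_j\leq2^{j+1}$, so $\sigma_j^p-\sigma_{j-1}^p\leq p\sigma_j^{p-1}2^jt_j\lesssim2^{jp}t_j$. We apply this inequality pointwise, using \eqref{c1} and $N\min(1,p)\geq2$, and then integrate:
$$
\int_\bbT\Bigl(\sum_{j\geq K}\abs{\chi_j}\Bigr)^p
\lesssim\sum_{j\geq K}2^{jp}\norm{G_j}^2
\lesssim\sum_{j\geq K}2^{jp}\eps(2^j)
\lesssim\int\Psi_{2^K}\,d\rho_u.
$$
The last step is a summation of geometric series, using $4N>p+1$. Thus $\chi=\sum_{j\geq K}\chi_j$ converges in $L^p$.

As $L\to\infty$, we have $G_L\to0$ boundedly and in measure, so $\varphi\ov{a_L}\to\varphi$ in $L^r$. By \eqref{a1}, the difference of the two sides of \eqref{c5} lies in the closed subspace $H^r_-$. Hence $\varphi\sim\psi_K+\chi$, which proves the lemma.
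\end{proof}

Letting $\Lambda\to0$ in Lemma~\ref{lma.c1} and $K\to-\infty$ in Lemma~\ref{lma.c2}, we obtain Theorem~\ref{thm.a2}. \qed

\section{The flow of the cubic Szeg\H{o} equation}\label{sec.d}

\subsection{The Lax pair and the evolution of $f_x$ and $h_x$}
As in \cite{GP}, for $u\in X$ and $t\in\bbR$ we introduce
$$
\Sigma=e^{itH_u^2}Se^{-it\wt H_u^2},\qquad q=e^{itH_u^2}\1,\qquad e_m=\Sigma^mq,\quad m\geq0.
$$
The operator $\Sigma$ is an isometry and $\Sigma^*q=0$, so the vectors $e_m$ are orthonormal.

By \cite{GG00}, every smooth solution $v$ of \eqref{a3} satisfies
\begin{equation}
\frac{d}{dt}H_v=[\tfrac i2H_v^2-iT,H_v],\qquad\text{where }Tg=\bbP(\abs{v}^2g).
\label{d1}
\end{equation}
The following lemma is a variant of the explicit formula of \cite{GG2}.

\begin{lemma}\label{lma.d1}
Let $u$ be smooth and $v=\Phi(t)u$. Then $\rho_v=\rho_u$ and
\begin{gather}
\jap{f_x(v),z^m}=\jap{R_x(u)q,e_m},\qquad\jap{h_x(v),z^m}=\jap{h_x(u),e_m},
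\label{d2}\\
i\partial_tf_x(v)=Tf_x(v)-H_v^2f_x(v),\qquad i\partial_th_x(v)=Th_x(v).
\label{d3}
\end{gather}
\end{lemma}
\begin{proof}
Let $V$ be the unitary solution of $iV'=TV$, $V(0)=I$; then $v=Vu$. By \eqref{d1}, $(H_v^2)'=-i[T,H_v^2]$. So $H_v^2=VH_u^2V^*$ and, by \eqref{b5}, $\wt H_v^2=V\wt H_u^2V^*$. Since $T\1=H_v^2\1$, we have $(V^*\1)'=iH_u^2V^*\1$, and therefore $V^*\1=q$. It follows that $\rho_v=\rho_u$ and
$$
f_x(v)=VR_x(u)q,\qquad h_x(v)=R_x(v)v=Vh_x(u).
$$
Differentiating these relations gives \eqref{d3}. Next, using $S^*TS=T$, $T\1=H_v^2\1$ and \eqref{b5},
$$
[T,S]=\Pi_{\1}TS=\Pi_{\1}H_v^2S=H_v^2S-S\wt H_v^2.
$$
Thus $Y=V^*SV$ solves $Y'=i(H_u^2Y-Y\wt H_u^2)$, $Y(0)=S$, and so $Y=\Sigma$. Hence $V^*z^m=e_m$, and \eqref{d2} follows.
\end{proof}

The key point is that no norm is lost in \eqref{d2} when $u$ is rough.

\begin{theorem}\label{thm.d2}
For all $u\in X$, $t\in\bbR$ and $x>0$,
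$$
\sum_{m=0}^\infty\abs{\jap{R_xq,e_m}}^2=\norm{f_x}^2,\qquad\sum_{m=0}^\infty\abs{\jap{h_x,e_m}}^2=\norm{h_x}^2.
$$
\end{theorem}
We postpone the proof to Section~\ref{sec.e}.

\subsection{Proof of Theorem~\ref{thm.a3}}
Let $u_n$ be smooth, $u_n\to u$ in $X^p$ and $t_n\to t$. We claim that $v_n=\Phi(t_n)u_n$ converges in $X^p$.

By \eqref{d2} and Lemma~\ref{lma.b1}, the Fourier coefficients of $f_x(v_n)$ converge to $\jap{R_x(u)q,e_m}$. Since $\rho_{v_n}=\rho_{u_n}$, we also have $\norm{f_x(v_n)}=\norm{f_x(u_n)}\to\norm{f_x(u)}$. By Theorem~\ref{thm.d2}, this is the norm of the weak limit, so $f_x(v_n)$ converges in $H^2$. The same argument applies to $h_x(v_n)$.

For a fixed $K$, the function $\psi_K(v_n)$ from \eqref{c4} is a fixed polynomial in finitely many functions $\ov{f_x(v_n)}$ and $h_x(v_n)$. These are uniformly bounded by \eqref{b3}. Hence $\psi_K(v_n)$ converges in $L^p$ as $n\to\infty$.

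Now choose symbols $\varphi_n$ of $u_n$ that converge in $L^p$. By Lemmas~\ref{lma.c2} and \ref{lma.c1},
$$
\norm{v_n-\psi_K(v_n)}_{X^p}^p\leq C_p\int\Psi_{2^K}\,d\rho_{u_n}\leq C_p'\int_\bbT\Psi_{2^K}(\abs{\varphi_n}).
$$
The functions $\abs{\varphi_n}^p$ are uniformly integrable, so the right hand side tends to zero as $K\to\infty$, uniformly in $n$. Thus $v_n$ is a Cauchy sequence, and the claim follows.

By interlacing two sequences, we see that the limit depends only on $(t,u)$; we denote it by $\Phi(t)u$. A diagonal argument shows that this map is continuous on $\bbR\times X^p$. Its uniqueness, its independence of $p$, and (i) follow from the density of smooth functions. Part (ii) follows from Lemmas~\ref{lma.d1} and \ref{lma.b1}, and (iii) from (ii) and Theorem~\ref{thm.a2}. \qed

\begin{remark*}
By continuity, \eqref{d2} holds for all $u\in X^p$. If $\varphi\in L^p$ is a symbol of $v$, then $h_x(v)\sim\varphi\ov{f_x(v)}$, which tends to $\varphi$ in $L^p$ as $x\to0$. So the extended flow is given explicitly by
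$$
\Phi(t)u=\lim_{x\to0}\sum_{m=0}^\infty\jap{h_x(u),\Sigma^mq}z^m\quad\text{ in }X^p.
$$
\end{remark*}

\subsection{Sharpness: proof of Proposition~\ref{prp.a5} for $H^p$}
Let $w=z^{2n}F_n$, where $F_n$ is the Fej\'er kernel, so that $\wh w_k=(1-\abs{k-2n}/n)_+$. Then $\norm{w}_{L^1}=1$ and $\norm{w}_{L^5}^5\leq n^4$. Since $w\to0$ a.e. as $n\to\infty$, we also have $\norm{w}_{L^p}\to0$ for $p<1$. For large $n$ and $0\leq j\leq n$,
$$
\wh w_j=0,\qquad\jap{\abs{w}^2w,z^j}=\sum_{k,l}\wh w_k\wh w_l\wh w_{k+l-j}\geq cn^2,
$$
as one sees by keeping only the terms with $k,l\in[6n/5,7n/5]$.

Let $a>0$ and $u(t)=\Phi(t)(aw)$. By the boundedness of $\bbP$ on $L^{5/3}$ and Theorem~\ref{thm.a3} with $p=5$,
$$
\abs{\partial_t^2\wh u_j}\leq3\int_\bbT\abs{u}^2\abs{\bbP(\abs{u}^2u)}\leq C\norm{u}_{L^5}^5\leq C'a^5n^4.
$$
Take $t=\tau/(an)^2$ with a small absolute constant $\tau>0$. Taylor's formula gives $\abs{\wh u_j(t)}\geq c'a$ for $0\leq j\leq n$.

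For $p<1$, we use $\norm{u(t)}_{H^p}\geq\abs{\wh u_0(t)}$ and choose $a=\norm{w}_{L^p}^{-1/2}$. For $p=1$, we use Hardy's inequality $\sum_j\abs{\wh u_j}/(j+1)\leq\pi\norm{u}_{H^1}$ and choose $a=(\log n)^{-1/2}$. In both cases $t\to0$, $\norm{u(0)}_{H^p}\to0$ and $\norm{u(t)}_{H^p}\to\infty$. \qed

\subsection{Sharpness: proof of Proposition~\ref{prp.a5} for $W^{s,2}$}
Let $0<\eps<1$, $\kappa>0$, $r=\sqrt{1-\eps}$ and $c=\sqrt{\kappa\eps}$. For any finite Blaschke product $\theta$ with $\theta(0)=0$, the function
$$
u(t)=\frac{c\,e^{-it\kappa/\eps}}{1-re^{-it\kappa}\theta}
$$
is a smooth solution of \eqref{a3} with $\norm{u(t)}^2=\kappa$. Indeed, for $\theta=z$ this is the travelling wave of \cite{GG00}, and composition with $\theta$ is an isometry of $L^2$ commuting with $\bbP$.

Fix a large integer $M$; below, $\eps$ is small depending on $M$, and the constants in $\lesssim$ are independent of both. We take $\kappa=\eps^{2s}M^{-s/2}$ and
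$$
\theta=1-\frac1G,\qquad G(z)=\frac1{2M+1}\sum_{\abs{j}\leq M}\frac1{1-\zeta_jz},\qquad\zeta_j=e^{ijM\eps}.
$$
We have $G(0)=1$, $\Re G>1/2$ in the disk and $\Re G=1/2$ a.e. on $\bbT$. So $\theta$ is a Blaschke product of degree $2M+1$ vanishing at the origin.

\emph{The norm is large at time $0$.} In the disk $\abs{1-\theta}\leq2\abs{1-r\theta}$, so $\abs{u(0)}\leq2c\abs{G}$. Integrating over the circle $\abs{z}^2=y$ with $y=1-\eps/\sqrt M$, we get
$$
\sum_ky^k\abs{\wh u_k(0)}^2\lesssim\frac{c^2}{M^2}\sum_{j,l}\frac1{\abs{1-y\zeta_j\ov{\zeta_l}}}
\lesssim\frac{c^2}{M(1-y)}+\frac{c^2}{M\eps}\lesssim\frac\kappa{\sqrt M}.
$$
Since $y^k\geq1/4$ for $k\leq\sqrt M/\eps$, at least half of $\norm{u(0)}^2$ comes from the frequencies $k>\sqrt M/\eps$. Hence $\norm{u(0)}_{W^{s,2}}^2\gtrsim M^{s/2}$.

\emph{The norm is small shortly before.} Let $\alpha=\eps^\gamma$ with a fixed $\gamma\in(2s,1)$, and let $z_0=re^{-i\alpha}$. Up to a unimodular constant, $u(-\alpha/\kappa)$ equals $v\circ\theta$, where $v(z)=c/(1-\ov{z_0}z)$. Let $\eps\to0$ with $M$ fixed. In the Taylor expansion of $G(z_0)$ with respect to the angles $jM\eps$, the linear terms cancel. So
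$$
G(z_0)=(1-z_0)^{-1}+O(\eps^2\alpha^{-3}),\qquad\theta(z_0)=z_0+O(\eps^2/\alpha)=z_0+o(\eps).
$$
It follows that $\jap{v\circ\theta,v}=c\,v(\theta(z_0))=\kappa(1+o(1))$, that is, $\norm{v\circ\theta-v}^2=o(\kappa)$. The Dirichlet integral $\sum_kk\abs{\wh v_k}^2$ of $v$ is at most $\kappa/\eps$, and that of $v\circ\theta$ is $2M+1$ times as large. Interpolating between $L^2$ and $W^{1/2,2}$, we find
$$
\norm{v}_{W^{s,2}}^2\lesssim\kappa\eps^{-2s}=M^{-s/2},\qquad\norm{v\circ\theta-v}_{W^{s,2}}^2=o(1).
$$
Thus, for $\eps$ small enough, $\norm{u(-\alpha/\kappa)}_{W^{s,2}}^2\lesssim M^{-s/2}$ and $\alpha/\kappa\leq1/M$. It remains to take $u(-\alpha/\kappa)$ as the initial datum and let $M\to\infty$. \qed

\section{Proof of Theorem~\ref{thm.d2}}\label{sec.e}

\subsection{Reduction to the spectral measures of $e_m$}
By \eqref{b4}, we have $\Sigma\wt R_x\Sigma^*=R_x-J_x^{-1}\Pi_{R_xq}$, and therefore
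$$
J_x(R_x-\Sigma R_x\Sigma^*)=\Pi_{R_xq}+x\Pi_{\Sigma h_x}.
$$
Let us evaluate the quadratic forms on $e_0,\dots,e_m$ and add the results. Since $\Sigma^*e_0=0$ and $\Sigma^*e_{k}=e_{k-1}$, the left hand side telescopes:
\begin{equation}
J_x\jap{R_xe_m,e_m}=\sum_{k\leq m}\abs{\jap{R_xq,e_k}}^2+x\sum_{k<m}\abs{\jap{h_x,e_k}}^2.
\label{e1}
\end{equation}
We have $\norm{R_xq}=\norm{f_x}$ and, by \eqref{b3}, $\norm{f_x}^2+x\norm{h_x}^2=J_x$. In view of Bessel's inequality, it suffices to prove that $\jap{R_xe_m,e_m}\to1$. This will follow if the spectral measures $\nu_m$ of $\abs{H_u}$ associated with $e_m$ converge weakly to the point mass at $0$.

Keeping only the term $\abs{\jap{R_xq,e_0}}^2=J_x^2$ in \eqref{e1}, we get $\int(1+xs^2)^{-1}d\nu_m(s)\geq J_x$ for all $m$. Since $J_x\to1$ as $x\to0$, the family $\nu_m$ is tight. Writing $R=R_1$ and $\wt R=\wt R_1$, it is now enough to prove that
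\begin{equation}
\int\frac{s^4}{(1+s^2)^6}\,d\nu_m(s)=\norm{(I-R)R^2e_m}^2\to0,\qquad m\to\infty.
\label{e2}
\end{equation}

\subsection{A localised trace class bound}
\begin{lemma}\label{lma.e1}
The operator $B=R^2\Sigma-SR^2$ is trace class.
\end{lemma}
\begin{proof}
Let $\equiv$ denote equality modulo trace class operators. By \eqref{b4}, the operators $\wt R-R$ and $S\wt R-RS$ have rank at most one. In particular, $\Sigma\wt R\equiv R\Sigma$. Since $H_u^2R=I-R$ and $\wt H_u^2\wt R=I-\wt R$, we have, in the strong sense,
$$
\frac{d}{d\tau}\,Re^{i\tau H_u^2}Se^{-i\tau\wt H_u^2}\wt R=ie^{i\tau H_u^2}(S\wt R-RS)e^{-i\tau\wt H_u^2}.
$$
The right hand side is continuous in the trace norm. Integrating from $0$ to $t$ gives $R\Sigma\wt R\equiv RS\wt R$. Hence
$R^2\Sigma\equiv R\Sigma\wt R\equiv RS\wt R\equiv S\wt R^2\equiv SR^2$.
\end{proof}

\subsection{Proof of \eqref{e2}}
The following argument is a discrete form of the estimate behind Pearson's theorem in scattering theory \cite{Pearson}. Fix $l\geq1$ and put
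$$
Z=R^2\Sigma^l-S^lR^2=\sum_{j=0}^{l-1}S^{l-1-j}B\Sigma^j,\qquad B_l=Z\Sigma-SZ=B\Sigma^l-S^lB.
$$
Then $\norm{Z}\leq2$, and $Ze_k\to0$ as $k\to\infty$ because $Z$ is compact. From $Ze_{k+1}=SZe_k+B_le_k$ we get
$$
\norm{Ze_k}^2-\norm{Ze_{k+1}}^2\leq2\abs{\jap{Z^*S^*B_le_k,e_k}}.
$$
Let $Q_n$ be the orthogonal projection onto the closed span of $\{e_k\}_{k\geq n}$. Summing over $k\geq n$ and using $\Sigma^lQ_n=Q_n\Sigma^lQ_n$, we obtain
$$
\norm{R^2e_{n+l}-S^lR^2e_n}^2=\norm{Ze_n}^2\leq4\norm{B_lQ_n}_{\rm tr}\leq8\norm{BQ_n}_{\rm tr}.
$$
On the other hand, for $g=R^2e_n\in\Dom H_u$, the spectral theorem and \eqref{b2} give
$$
\norm{(I-R)S^lg}\leq\norm{H_uS^lg}=\norm{(S^*)^lH_ug}\to0,\qquad l\to\infty.
$$
Therefore $\limsup_m\norm{(I-R)R^2e_m}^2\leq8\norm{BQ_n}_{\rm tr}$ for every $n$. Since $B$ is trace class and $Q_n\to0$ strongly, the right hand side tends to zero. This proves \eqref{e2} and Theorem~\ref{thm.d2}. \qed

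\section{Proof of Theorem~\ref{thm.a4}}\label{sec.f}

By Theorem~\ref{thm.a3}, for $u_0\in H^3$ the trajectory $\Phi(t)u_0$ is a limit of smooth solutions in $C(I;H^3)$, so it is a weak solution.

Now let $u$ be any weak solution. Integrating the equations for the Fourier coefficients, we see that after a modification on a null set, $u$ is a continuous map from $I$ to $X^1$ with
\begin{equation}
u(t)-u(t')\sim-i\int_{t'}^t\abs{u}^2u\,d\tau,\qquad t,t'\in I.
\label{f1}
\end{equation}
We may assume $t_0=0$. We first show that the equations \eqref{d3} remain valid for $u$. We then turn them into a triangular system of linear equations.

\subsection{The evolution of $f_x$ and $h_x$ for weak solutions}
\begin{lemma}\label{lma.f1}
Fix $x>0$ and a polynomial $a$. Then $R_x(v)a$ and $H_vR_x(v)a$ are bounded in $H^\infty$, uniformly in $v\in X$.
\end{lemma}
\begin{proof}
By \eqref{b4}, and then by \eqref{b2} and the identity $xH_vh_x=\1-f_x$,
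\begin{align*}
R_xa&=SR_xS^*a+J_x^{-1}\bigl(\jap{a,f_x}f_x+x\jap{a,Sh_x}Sh_x\bigr),\\
H_vR_xa&=S^*H_vR_xS^*a+J_x^{-1}\bigl(\jap{f_x,a}h_x-\jap{Sh_x,a}S^*f_x\bigr).
\end{align*}
The terms containing $J_x^{-1}$ are uniformly bounded by \eqref{b3}. The claim follows by induction on the degree of $a$.
\end{proof}

\begin{lemma}\label{lma.f2}
The Fourier coefficients of $f_x=f_x(u(t))$ and $h_x=h_x(u(t))$ are absolutely continuous in $t$, and coefficientwise, for a.e. $t$,
\begin{equation}
i\partial_tf_x=\bbP(\abs{u}^2f_x)-H_u^2f_x,\qquad i\partial_th_x=\bbP(\abs{u}^2h_x).
\label{f2}
\end{equation}
Moreover, $\rho_{u(t)}$ does not depend on $t$, and $u(t)\in H^3$ for every $t\in I$.
\end{lemma}
\begin{proof}
Let $v,w\in X^1$, and let $\delta\in L^1$ be a symbol of $v-w$. If $v$ and $w$ are smooth, the resolvent identity gives
\begin{align*}
R_x(v)-R_x(w)&=-xR_x(v)(H_\delta H_w+H_vH_\delta)R_x(w),\\
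H_vR_x(v)-H_wR_x(w)&=R_x(v)(H_\delta-xH_vH_\delta H_w)R_x(w).
\end{align*}
Apply these operators to $\1$ and take the inner product with a polynomial $a$. With $b=R_x(v)a$, we get
\begin{equation}
\begin{aligned}
\jap{f_x(v)-f_x(w),a}&=-x\jap{\delta,h_x(w)b}-x\jap{f_x(w)H_vb,\delta},\\
\jap{h_x(v)-h_x(w),a}&=\jap{\delta,f_x(w)b}-x\jap{h_x(w)H_vb,\delta}.
\end{aligned}
\end{equation}
The four functions paired with $\delta$ are uniformly bounded, by \eqref{b3} and Lemma~\ref{lma.f1}. By Lemma~\ref{lma.b1}, they depend continuously in measure on $(v,w)\in X^1\times X^1$. So these two identities extend to all $v,w\in X^1$.

Together with \eqref{f1}, they show that $\jap{f_x(u(t)),a}$ is absolutely continuous. They also show that at every Lebesgue point of the $L^1$-valued function $\abs{u}^2u$, its derivative is $D(u(t))$, where $D(v)$ denotes the right hand side of the first identity with $w=v$ and $\delta=-i\abs{v}^2v$. Applying this to smooth solutions and comparing with \eqref{d3}, we find for all smooth $v$
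$$
iD(v)=\jap{\abs{v}^2f_x(v),a}-\jap{H_v^2f_x(v),a}.
$$
Both sides are continuous on $H^3$, since $H_v^2f_x=(\1-f_x)/x$. So the identity holds on $H^3$. This proves the first equation in \eqref{f2}, and the second is proved in the same way.

Finally, for a.e. $t$,
$$
i\partial_tJ_x=\int_\bbT\abs{u}^2f_x-\jap{H_uh_x,\1}=\jap{u,h_x}-\jap{u,h_x}=0.
$$
The function $x\mapsto J_x=\int(1+xs^2)^{-1}d\rho_u(s)$ determines $\rho_u$, so $\rho_{u(t)}$ is constant. Since $u(t)\in H^3$ for some $t$, Theorem~\ref{thm.a2} gives $u(t)\in H^3$ for all $t$.
\end{proof}

The functions $f_x$, $h_x$ are bounded on $I\times\bbT$ and continuous in $t$ with values in $H^2$. The right hand sides of \eqref{f2} lie in $L^{3/2}(I\times\bbT)$. Therefore inner products of these functions and of their shifts are absolutely continuous and obey the Leibniz rule. To see this, apply the rule to the Fej\'er means and use dominated convergence.

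\subsection{A triangular system}
Let $\rho=\rho_{u(0)}$. In $L^2(\rho)$, with the inner product $(\cdot,\cdot)$, let $A$ be the operator of multiplication by $s^2$ and let $e$ be the constant function $1$. Let $\calR$ be the linear span of the functions $r_x(s)=(1+xs^2)^{-1}$, $x>0$. The set $(I+A)\calR$ contains all $r_x$ with $x\neq1$, so it is dense by the uniqueness theorem for Stieltjes transforms. Thus $\calR$ is a core for $A$.

Define the isometries $W(t):L^2(\rho)\to H^2$ and the contractions $M_m(t)$ in $L^2(\rho)$ by
$$
W(t)\gamma=\gamma(\abs{H_{u(t)}})\1,\qquad M_m(t)=W(t)^*S^mW(t),\quad m\geq0.
$$
Since $Wr_x=f_x$, the family $W(t)$ is strongly continuous. Also, $M_0=I$, and for $m\geq1$ the range of $M_m$ is orthogonal to $e$.

Let $\gamma,\beta\in\calR$. By \eqref{f2}, $i\partial_tW\gamma=\bbP(\abs{u}^2W\gamma)-WA\gamma$. Furthermore,
$$
\bbP(\abs{u}^2z^mW\gamma)-z^m\bbP(\abs{u}^2W\gamma)=\sum_{k=1}^mc_k(\gamma)z^{m-k},\qquad c_k(\gamma)=\int_\bbT\abs{u}^2z^kW\gamma.
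$$
So the Leibniz rule gives
\begin{equation}
i\frac d{dt}(M_m\gamma,\beta)=(M_m\gamma,A\beta)-(M_mA\gamma,\beta)-\sum_{k=1}^mc_k(\gamma)\,(M_{m-k}e,\beta).
\label{f4}
\end{equation}
The coefficient $c_k(\gamma)$ is determined by $M_k$. Indeed, $WAr_y=H_uh_y=\bbP(u\ov{h_y})$, and $h_y=R_yu\to u$ in $H^2$ as $y\to0$, so
\begin{equation}
c_k(\gamma)=\lim_{y\to0}(M_k\gamma,Ar_y).
\label{f5}
\end{equation}

\subsection{Uniqueness}
By Lemma~\ref{lma.f2}, $u(0)\in H^3$, so $v(t)=\Phi(t)u(0)$ is also a weak solution, with the same measure $\rho$. Let us prove by induction on $m$ that $u$ and $v$ produce the same operators $M_m(t)$.

Suppose that $m\geq1$ and that this is true for all smaller indices. Let $Z(t)$ be the difference of the two operators $M_m(t)$. It is bounded and weakly continuous, its range lies in $e^\perp$, and $Z(0)=0$. Subtract the two equations \eqref{f4}, taking $\beta\perp e$. The terms with $k=m$ vanish. The terms with $k<m$ cancel, by \eqref{f5} and the induction hypothesis. Hence
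\begin{equation}
i\frac d{dt}(Z\gamma,\beta)=(Z\gamma,A'\beta)-(ZA\gamma,\beta),\qquad A'\beta:=A\beta-(A\beta,e)e.
\label{f6}
\end{equation}
Since $\calR$ is a core and $(r_1,e)\neq0$, the set $\calR\cap e^\perp$ is dense in $\Dom A':=\Dom A\cap e^\perp$ in the graph norm of $A$. So the integrated form of \eqref{f6} extends to all $\gamma\in\Dom A$ and $\beta\in\Dom A'$. For such vectors, $(Z\gamma,\beta)$ is continuously differentiable in $t$.

The operator $A'$ is self-adjoint in $e^\perp$, because it is symmetric and $I+A'$ is onto. Indeed, given $g\perp e$, choose $c$ such that $\beta=(I+A)^{-1}(g-ce)$ is orthogonal to $e$; then $(I+A')\beta=g$. Now \eqref{f6} shows that $(Z(t)e^{-itA}\gamma,e^{-itA'}\beta)$ has zero derivative. Thus $Z(t)=0$, and the induction is complete.

Since $\jap{z^m,f_x}=(M_me,r_x)$, we conclude that $f_x(u(t))=f_x(v(t))$. By \eqref{b3}, $\abs{h_x(u(t))}=\abs{h_x(v(t))}$, and letting $x\to0$ gives $\abs{u}=\abs{v}$. By \eqref{f2}, the bounded function $d=h_x(u)-h_x(v)$ therefore satisfies $i\partial_td=\bbP(\abs{u}^2d)$ and $d(0)=0$. The Leibniz rule shows that $\norm{d}^2$ is constant, so $d=0$. Letting $x\to0$ once more, we obtain $u=v$. \qed

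\end{document}
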